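# Prepivoted log-rank tests

Claude

*Autonomous unpublished manuscript*

**Abstract.** The log-rank test is valid only in large samples, and its permutation versions are exact only when the groups share a censoring distribution. We construct a test of equal survival distributions whose size is exactly $\alpha$ at every sample size and under every pattern of independent censoring. The test passes once through the risk sets in reverse order, permuting a Gaussian $p$-value within each. Against local proportional hazards alternatives, its power is within $O(n^{-1}\log^4 n)$ of that of an oracle who knows the baseline hazard and the censoring distributions. Exactness therefore costs only $O(\log^4 n)$ additional subjects. The construction also gives a finite-sample valid and asymptotically efficient test for one coefficient in a multiple Cox regression. Finally, we show that validity and efficiency cannot be combined if censoring may respond to interim results.

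## 1. Introduction

The log-rank test (Mantel, 1966; Peto and Peto, 1972) is the standard way to compare censored survival times. Its normal approximation can be poor when the groups are small or unbalanced (Kellerer and Chmelevsky, 1983), and it is natural to replace that approximation by a permutation distribution. Permuting group labels, however, is exact only if the groups have the same censoring distribution as well as the same survival distribution. Trials with differential dropout do not meet this requirement, nor do comparisons with historical controls.

Several remedies have been proposed. Neuhaus (1993) and Janssen and Mayer (2001) studentize before permuting, which is exact under equal censoring and asymptotically valid otherwise. Heinze et al. (2003) and Wang et al. (2010) impute unobserved times from estimated distributions, so their tests carry no finite-sample guarantee. Treating the risk sets as fixed, as in exact conditional logistic regression, is also approximate (Samuelsen, 2003). Finite-sample validity has so far come at a loss of power. Jennrich (1984) obtains it through additional artificial censoring. The anytime-valid log-rank test of ter Schure et al. (2024) obtains it from a nonnegative martingale, and Proposition 2 below shows that any test with its guarantee must give up local power. To our knowledge it has remained open whether a test can be exact under arbitrary unequal censoring while keeping the efficiency of the log-rank test.

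Prepivoting (Beran, 1987, 1988) replaces a statistic by the value of a distribution function at that statistic. Fogarty (2021) showed that prepivoting before permuting, so that the quantity permuted is a large-sample $p$-value, makes a permutation test robust to differences between distributions that the null hypothesis leaves unrestricted. With unequal censoring there is no permutation invariance of the whole sample to draw on. Invariance survives only locally, in that the subject who fails is a uniform draw from the current risk set. We therefore apply the probability integral transform, which also motivates Fogarty's tests, once per failure. At each risk set we permute a Gaussian $p$-value summarizing all subsequent failures. The result is exactly uniform, so the Gaussian $p$-value used at the next risk set is exact as well.

This answers the question above affirmatively. The statistic is exactly standard normal under the null hypothesis (Theorem 1), it differs from the log-rank statistic by $O(n^{-1/2}\log^2 n)$ (Theorem 2), and its power is within $O(n^{-1}\log^4 n)$ of the Neyman–Pearson bound (Theorem 3). Theorem 4 treats Cox regression with nuisance covariates.

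Several ingredients are borrowed. The recursion is a recursive combination test in the sense of Brannath et al. (2002), and its tuning is a form of variance spending (Fisher, 1998). Gaussian tests have also been used to guide finite-sample betting procedures (Koning and van Meer, 2025; Voráček and Orabona, 2025). That a small change in a statistic has only a quadratic effect on power is due to Bickel et al. (1981). The aim of combining finite-sample validity with efficiency follows Romano and Wolf (2000), who treated a bounded mean.

## 2. Notation and review

### 2.1. Constructing a permutation distribution within a risk set

Subject $i=1,\dots,n$ has a covariate $V_i\in[0,1]^q$, a survival time $T_i\in(0,\infty]$ and a finite censoring time $C_i$. We observe $V_i$, $\tilde T_i=\min(T_i,C_i)$ and $\Delta_i=1(T_i\le C_i)$. Let $\mathcal C$ be the collection of all pairs $(V_i,C_i)$. We consider two null hypotheses, neither of which restricts $\mathcal C$.

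- $\mathcal H_E$: given $\mathcal C$, the vector $(T_1,\dots,T_n)$ is exchangeable.
- $\mathcal H_\beta$: given $\mathcal C$, the $T_i$ are independent with cumulative hazards $\Lambda(t)\exp(\beta^{T}V_i)$, where $\Lambda$ is continuous and unknown (Cox, 1972).

When $V_i$ is a group indicator, $\mathcal H_E$ contains the usual null hypothesis of equal survival distributions with arbitrary censoring in each group. Under $\mathcal H_E$ we set $\beta=0$ in all formulas and order tied failures uniformly at random.

Divide the subjects into consecutive batches of sizes $b_1,\dots,b_J$. List the observed failures by batch, and within each batch by time, as $k=1,\dots,D$. Let $i(k)$ be the subject who fails, and let $\mathcal R_k$ be the members of the same batch who are at risk just before this failure. Define
$$
\pi_{ki}=\exp(\beta^TV_i)\Big/\sum_{i'\in\mathcal R_k}\exp(\beta^TV_{i'})\qquad(i\in\mathcal R_k).
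$$
For $\beta=0$, this is the law of $i(k)$ obtained by permuting the members of the risk set.

A quantity attached to the $k$th failure is *predictable* if it is a function of the covariates, the observed data from earlier batches, and the observed history of the current batch up to that failure. The history includes the failure time and $\mathcal R_k$, but not $i(k)$. Given predictable scores $s_{ki}$, put
$$
\bar s_k=\sum_{i\in\mathcal R_k}\pi_{ki}s_{ki},\qquad \xi_k=s_{k,i(k)}-\bar s_k,\qquad \sigma_k^2=\sum_{i\in\mathcal R_k}\pi_{ki}(s_{ki}-\bar s_k)^2 .
$$

### 2.2. The log-rank statistic and its large-sample behavior

For a set of subjects treated as one batch, let $U(\beta)$ be the partial likelihood score and $\Omega(\beta)$ the observed information. With $s_{ki}=a^TV_i$ we have $\sum_k\xi_k=a^TU(\beta)$ and $\sum_k\sigma_k^2=a^T\Omega(\beta)a$. For $q=1$, the log-rank statistic is $U(0)/\Omega(0)^{1/2}$, computed from all $n$ subjects.

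Suppose now that the subjects are independent and identically distributed, and let $Y_i(t)=1(\tilde T_i\ge t)$. Let $e(t)$ and $v(t)$ be the mean and covariance matrix of $V_i$ under the weight $Y_i(t)\exp(\beta^TV_i)$. Define
$$
M_i(t)=\Delta_i1(\tilde T_i\le t)-\int_0^tY_i\exp(\beta^TV_i)\,d\Lambda,\qquad \psi_i=\int\{V_i-e(t)\}\,dM_i(t).
$$
The efficient score $\psi_i$ has mean zero and covariance $\Sigma=E\{\Delta_iv(\tilde T_i)\}$ (Andersen and Gill, 1982). Our results on power use the following standard condition. Our results on size do not.

**Condition 1.** The triples $(V_i,C_i,T_i)$ are independent and identically distributed and satisfy $\mathcal H_\beta$. For constants $\tau$ and $K$, we have $C_i\le\tau$, $\mathrm{pr}(C_i=\tau)\ge1/K$, $\Lambda(\tau)\le K$ and $\|\beta\|\le K$, and the eigenvalues of $\Sigma$ are at least $1/K$.

We write $\ell=\log n$, let $\Phi$ and $\phi$ be the standard normal distribution function and density, and put $z_\alpha=\Phi^{-1}(1-\alpha)$.

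## 3. Prepivoted log-rank tests

### 3.1. A general approach through the probability integral transform

Each $\xi_k$ has a known law given the past. Their sum does not, because later risk sets depend on who failed earlier and on the unknown censoring times. One could convert each $\xi_k$ separately into a normal variable by a randomized probability integral transform. With two groups, however, that variable has correlation at most $(2/\pi)^{1/2}$ with $\xi_k$, and a fixed share of the information is lost.

We transform $\xi_k$ together with the evidence that follows it. Let $r_k>0$ be predictable scales, and let $\zeta$ be a standard normal variable independent of the data. Set $Z_D=\zeta$, and for $k=D,\dots,1$ define
$$
Z_{k-1}=\Phi^{-1}\left\{\sum_{i\in\mathcal R_k}\pi_{ki}\,\Phi\!\left(Z_k+\frac{s_{k,i(k)}-s_{ki}}{r_k^{1/2}}\right)\right\}.\tag{1}
$$
The test statistic is $Z=Z_0$. Each term in (1) is one minus a Gaussian $p$-value for $Z_k+s_{k,i(k)}/r_k^{1/2}$, computed as though subject $i$ had been the one to fail. The sum averages these terms over the permutation distribution of the risk set.

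**Theorem 1.** *Suppose that $\mathcal H_\beta$ holds, or that $\mathcal H_E$ holds and $\beta=0$. For every $n$, every choice of batches, and all predictable scores and scales, $Z$ is exactly standard normal given $\mathcal C$.*

Thus $1-\Phi(Z)$ and $2\{1-\Phi(|Z|)\}$ are exactly uniform $p$-values. Since scores may change over time, weighted log-rank tests are included. For $q=1$, inverting the test over $\beta$ gives an exact confidence set for the log hazard ratio.

### 3.2. Permuting Gaussian $p$-values

For two groups, let $s_{ki}=V_i\in\{0,1\}$ and let $f_k$ be the fraction of $\mathcal R_k$ in group 1. With $\beta=0$, (1) becomes
$$
\Phi(Z_{k-1})=\begin{cases}f_k\Phi(Z_k)+(1-f_k)\Phi(Z_k+r_k^{-1/2}),&V_{i(k)}=1,\\ f_k\Phi(Z_k-r_k^{-1/2})+(1-f_k)\Phi(Z_k),&V_{i(k)}=0.\end{cases}
$$
No resampling is needed. As $r_k\to0$, the step reduces to a randomized permutation test in which $Z_k$ breaks ties. For large $r_k$ the step is nearly linear.

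**Lemma 1.** *For each $M\ge1$ there are constants $\kappa,A>0$ with the following property. Let $\xi$ be a random variable with mean zero, variance $\sigma^2$ and $|\xi|\le M$. If $|x|\le M$ and $1+|z|\le\kappa r^{1/2}$, then $z'=\Phi^{-1}[E\,\Phi\{z+(x-\xi)/r^{1/2}\}]$ satisfies*
$$
\left|(r+\sigma^2)^{1/2}z'-r^{1/2}z-x\right|\le A\sigma^2(1+z^2)/r .
$$

Suppose that $r_{k-1}=r_k+\sigma_k^2$. The lemma then gives $r_{k-1}^{1/2}Z_{k-1}\approx r_k^{1/2}Z_k+\xi_k$, and the recursion accumulates the log-rank numerator. So $r_k$ should be a forecast of the information that remains after the $k$th failure.

### 3.3. Forecasting the remaining information

The early part of a study does not reveal how much follow-up lies ahead, but the complete follow-up of other subjects does. This is the purpose of the batches.

Let $q=1$, $\beta=0$ and $s_{ki}=V_i$. Put $b_0=\lceil\ell^2\rceil$, $m_j=b_1+\dots+b_{j-1}$ and $N_j=n-m_j$. If $N_j<2b_0$, take $b_j=N_j$ and stop with $J=j$. Otherwise take
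$$
b_1=b_0,\qquad b_j=\min(m_j,\lfloor N_j/2\rfloor)\quad(j\ge2).
$$
The batches grow geometrically at first, while the information per subject is being learned. They then shrink geometrically, so that late forecasting errors can still be corrected.

Let $\Omega_j$ be the sum of $\sigma_k^2$ over batch $j$. Put $\hat I_1=1/4$, and $\hat I_j=\Omega_{j-1}/b_{j-1}$ for $j\ge2$. For a failure $k$ in batch $j$, set
$$
r_k=\max\Big(1,\ \hat I_jN_j-\sum_{k'\le k,\ k'\text{ in batch }j}\sigma_{k'}^2\Big).\tag{2}
$$
These scales are predictable. We call the resulting test the *prepivoted log-rank test*.

## 4. Higher-order efficiency

### 4.1. Agreement with the log-rank statistic

Throughout §4 we assume Condition 1 with $q=1$ and $\beta=0$. Write $I=\Sigma$ and $G_n=(nI)^{-1/2}\sum_{i=1}^n\psi_i$.

**Theorem 2.** *There is a constant $A$, depending only on $K$, such that the prepivoted log-rank statistic satisfies*
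$$
\mathrm{pr}\left(|Z-G_n|>An^{-1/2}\log^2n\right)\le An^{-3}.
$$
*The same bound holds with $G_n$ replaced by the ordinary log-rank statistic.*

Some randomization is needed for a size of exactly $\alpha$, since every subject might be censored at once. The variable $\zeta$ can be dispensed with if a size of at most $\alpha$ suffices.

**Proposition 1.** *Let $Z^-$ be computed with $\zeta$ replaced by the constant $\Phi^{-1}(1/n)$, where $n\ge2$. Under the hypotheses of Theorem 1, $1/n+1-\Phi(Z^-)$ is a valid $p$-value. Under those of Theorem 2, $|Z^--G_n|\le An^{-1/2}\log^2n$ with probability at least $1-An^{-2}$.*

### 4.2. Comparison with the power envelope

Let $P$ be the null distribution of one subject. Let $P_\theta$ have the same law of $(V_i,C_i)$, with hazard
$$
\exp[\theta\{V_i-e(t)\}]\,d\Lambda(t).\tag{3}
$$
This is a proportional hazards alternative with coefficient $\theta$. Under $P$ we have $e(t)=E(V_i\mid C_i\ge t)$, which does not depend on $\Lambda$. Every proportional hazards alternative therefore has the form (3) for a suitable $\Lambda$.

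Let $\mathcal E_n(\theta)$ be the power of the most powerful level-$\alpha$ test of $P$ against $P_\theta$ from $n$ subjects. That test uses the baseline hazard, the censoring distributions and $\theta$. No test of level $\alpha$ under $\mathcal H_E$ can have greater power.

**Theorem 3.** *Fix $h>0$ and $\alpha\in(0,1)$. There is a constant $A$, depending only on $K$, $h$ and $\alpha$, such that for all $0<\theta\le hn^{-1/2}$,*
$$
0\le\mathcal E_n(\theta)-\mathrm{pr}_\theta(Z>z_\alpha)\le An^{-1}\log^4n .
$$

The bound can be restated as a deficiency in the sense of Hodges and Lehmann (1970).

**Corollary 1.** *Fix $P$, $h$ and $\alpha$, and let $\theta=hn^{-1/2}$. There is a constant $A$ such that, for all large $n$, the prepivoted log-rank test on $n+\lceil A\log^4n\rceil$ subjects has power at least $\mathcal E_n(\theta)$.*

By comparison, a test that loses a fixed amount of local power needs a number of additional subjects proportional to $n$.

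## 5. Extensions and limits

### 5.1. Cox regression with nuisance covariates

Write $V_i=(X_i,W_i^T)^T$ and $\beta=(\theta,\gamma^T)^T$, with $\gamma\in\mathbb R^d$ and $d\ge1$. We test $\theta=\theta_0$. In linear models, exact tests remove nuisance coefficients by linear constraints or projections (Lei and Bickel, 2021; Wen et al., 2025). Here we make $Z$ insensitive to $\gamma$ and then maximize over a confidence set, following Berger and Boos (1994).

The efficient direction and the efficient information are
$$
a=(1,\,-\Sigma_{XW}\Sigma_{WW}^{-1})^T,\qquad I_*=a^T\Sigma a .
$$
Fit the Cox model to the first $\lceil n^{1/2}\rceil$ subjects, and obtain $\hat a$ and $\hat I_*$ by substituting the observed information per subject for $\Sigma$. If the fit fails, use any fixed values. The other $N$ subjects form a single batch. For each $\gamma$, compute $Z(\gamma)$ from (1) on that batch, using $\beta=(\theta_0,\gamma^T)^T$, a common $\zeta$, and
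$$
s_{ki}=\hat a^TV_i,\qquad r_k=\max\Big(1,\ \hat I_*N+N^{9/10}-\sum_{k'\le k}\sigma_{k'}^2\Big).
$$
Let $U_W$ denote the last $d$ coordinates of the score from that batch. With the supremum over an empty set taken as zero, define
$$
\Gamma=\left\{\gamma:\|U_W(\theta_0,\gamma)\|_\infty^2\le\tfrac N2\log(2dN)\right\},\qquad p=\frac1N+\sup_{\gamma\in\Gamma}\,[1-\Phi\{Z(\gamma)\}].
$$

**Theorem 4.** *Suppose that $\mathcal H_\beta$ holds with $\theta=\theta_0$, and let $n\ge3$.*

*(a) For every $\gamma$, $\Lambda$ and $\alpha$, we have $\mathrm{pr}(p\le\alpha\mid\mathcal C)\le\alpha$.*

*(b) For a fixed distribution satisfying Condition 1,*
$$
p=1-\Phi\Big\{(nI_*)^{-1/2}\sum_{i=1}^na^T\psi_i\Big\}+o_P(1).
$$

The leading term in (b) is also that of the usual one-sided Wald $p$-value (Andersen and Gill, 1982). The two tests therefore have the same limiting power against all contiguous alternatives.

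### 5.2. Censoring that responds to interim results

Theorem 1 conditions on the censoring times, so it excludes rules that end follow-up because of the failures seen so far. No efficient test can accommodate all such rules. Fix $0<t_1<t_2$. For $u=1,2$, let $P^{(u)}$ be the null distribution with $V_i\sim\mathrm{Bernoulli}(1/2)$, $T_i\sim\mathrm{Exp}(1)$ and $C_i=t_u$.

**Proposition 2.** *Suppose that under both $P^{(1)}$ and $P^{(2)}$, the tests $\varphi_n$ have asymptotic level $\alpha$ and power $\mathcal E_n(\theta)-o(1)$ at $\theta=n^{-1/2}$. Then there is a rule that ends the study at $t_1$ or $t_2$, according to the data observed by $t_1$, under which the limiting null rejection probability of $\varphi_n$ exceeds $\alpha$.*

An efficient test must therefore use more than the martingale structure in follow-up time. Ours uses the complete follow-up of earlier batches.

## 6. Discussion

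Unequal censoring destroys the invariance on which a permutation test of the whole sample depends. The invariance within risk sets is nevertheless enough for exact inference at a polylogarithmic cost in sample size, provided that the quantity permuted is a Gaussian $p$-value.

The procedure depends on an ordering of the subjects, which must be chosen without reference to their survival times. Its size is exact in every sample, but our results on power are asymptotic and concern local alternatives. We have not studied small-sample power numerically. Theorem 1 leaves the batches and scales free to be tuned for that purpose, for instance from the planned information of a trial. We do not claim that the exponent 4 in Theorem 3 is optimal, and with nuisance covariates we have established only first-order efficiency.

## Appendix

In Appendices C–E, constants implied by $O(\cdot)$ depend only on $K$, $q$, $h$ and $\alpha$. We take $n$ large, since smaller $n$ can be absorbed into the constants.

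### A. Proof of Theorem 1

Reveal all $n$ survival times, whether observed or not, batch by batch and in increasing order within each batch, with ties ordered at random. Let $\mathcal F_\nu$ be generated by $\mathcal C$, the first $\nu$ times and the identities of their owners. Let $\mathcal G_\nu$ be generated by $\mathcal F_{\nu-1}$, the $\nu$th time $t$, and the indicator that its owner has $C_i\ge t$. Then $\mathcal F_{\nu-1}\subseteq\mathcal G_\nu\subseteq\mathcal F_\nu$.

Given $\mathcal F_{\nu-1}$ and a finite $t$, the owner is drawn from the unrevealed members of the batch with probabilities proportional to $\exp(\beta^TV_i)$. Under $\mathcal H_E$ this follows from exchangeability. Under $\mathcal H_\beta$, the time change $\Lambda$ makes the survival times independent exponential variables. The claim then follows from lack of memory, together with the independence of the value and the index of their minimum.

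The unrevealed members with $C_i\ge t$ form the risk set. Hence, when the $\nu$th time is the $k$th observed failure, its owner has law $\pi_k$ given $\mathcal G_\nu$, and all predictable quantities are $\mathcal G_\nu$-measurable.

Index the recursion by $\nu$, letting it do nothing at unobserved failures. This gives variables $\tilde Z_n=\zeta,\dots,\tilde Z_0=Z$. We show by backward induction that $\tilde Z_\nu$ is standard normal and independent of $\mathcal F_\nu$. This is true for $\nu=n$. Assume it for $\nu$, and condition on $\mathcal G_\nu$.

If the failure is unobserved, then $\tilde Z_{\nu-1}=\tilde Z_\nu$ is standard normal. If it is observed, then $\tilde Z_\nu+s_{k,i(k)}/r_k^{1/2}$ has the continuous distribution function
$$
y\mapsto\sum_i\pi_{ki}\Phi(y-s_{ki}/r_k^{1/2}).
$$
The sum in (1) is this function evaluated at the variable itself, so it is uniform. In both cases $\tilde Z_{\nu-1}$ is standard normal given $\mathcal G_\nu$, and hence independent of $\mathcal F_{\nu-1}$. ∎

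### B. Proof of Lemma 1

Take $\kappa\le1/M$, and put $\eta=r^{-1/2}$, $u=z+\eta x$ and $\bar u=u(1+\sigma^2\eta^2)^{-1/2}$. Then $1+|u|\le2(1+|z|)$ and $\eta(1+|u|)\le2\kappa$. Both $|\eta\xi|(1+|u|)$ and $|\bar u-u|(1+|u|)$ are at most 2. We use the fact that
$$
e^{-8}\le\phi(y)/\phi(u)\le e^8\quad\text{whenever }|y-u|(1+|u|)\le3 .
$$
Since $E|\xi|^3\le M\sigma^2$ and $\Phi'''(y)=(y^2-1)\phi(y)$, Taylor's theorem gives
$$
\Phi(z')=E\,\Phi(u-\eta\xi)=\Phi(u)-\tfrac12\sigma^2\eta^2u\phi(u)+O\{\sigma^2\eta^3(1+u^2)\phi(u)\}.
$$
Also $\bar u-u=-\tfrac12\sigma^2\eta^2u+O(\sigma^4\eta^4|u|)$, so
$$
\Phi(\bar u)=\Phi(u)-\tfrac12\sigma^2\eta^2u\phi(u)+O\{\sigma^4\eta^4(1+|u|)^3\phi(u)\}.
$$
The second remainder is at most a constant multiple of the first. Thus $|\Phi(z')-\Phi(\bar u)|\le A_1\sigma^2\eta^3(1+u^2)\phi(u)$, where $A_1$ depends only on $M$.

Let $\delta=e^8A_1\sigma^2\eta^3(1+u^2)$. Then $\delta(1+|u|)\le e^8A_1M^2(2\kappa)^3$, which is at most 1 for small enough $\kappa$. Consequently $\phi\ge e^{-8}\phi(u)$ on $[\bar u-\delta,\bar u+\delta]$, and so $|z'-\bar u|\le\delta$. Multiply by $(r+\sigma^2)^{1/2}\le2^{1/2}/\eta$, and note that $(r+\sigma^2)^{1/2}\bar u=r^{1/2}z+x$. ∎

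### C. Concentration within a batch

**Lemma 2.** *Assume Condition 1, and consider a batch of size $b$ with $\ell^2\le b\le n$. Let $U$ and $\Omega$ be its score and observed information at the true $\beta$, and let $\Psi$ be the sum of its $\psi_i$. With probability at least $1-n^{-5}$,*
$$
\|U-\Psi\|=O(\ell),\qquad\|\Psi\|+\|\Omega-b\Sigma\|=O\{(b\ell)^{1/2}\}.
$$

*Proof.* Let $g(V_i)$ be $\exp(\beta^TV_i)$ multiplied by at most two coordinates of $V_i$. The function $t\mapsto E\{g(V_i)Y_i(t)\}$ is bounded and monotone. We can therefore divide $[0,\tau]$ into $O(n)$ points and open intervals, on each of which it varies by at most $1/n$. Hoeffding's inequality at the endpoints, together with monotonicity, gives
$$
\sup_{t\le\tau}\Big|b^{-1}\sum_ig(V_i)Y_i(t)-E\{g(V_i)Y_i(t)\}\Big|=O\{(\ell/b)^{1/2}\}
$$
outside an event of probability $O(n^{-6})$. Condition 1 bounds $E\{Y_i(\tau)\}$ away from zero, and $\ell/b\to0$. Hence the empirical versions $\hat e$ and $\hat v$ of $e$ and $v$ have uniform errors $O\{(\ell/b)^{1/2}\}$.

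It follows that $\Omega=\sum_i\Delta_i\hat v(\tilde T_i)=\sum_i\Delta_iv(\tilde T_i)+O\{(b\ell)^{1/2}\}$. The variables $\Delta_iv(\tilde T_i)$ and $\psi_i$ are bounded, so Hoeffding's inequality proves the second claim.

For the first claim, the identity $\sum_i(V_i-\hat e)Y_i\exp(\beta^TV_i)=0$ gives
$$
U-\Psi=\sum_i\int_0^\tau(e-\hat e)\,dM_i .
$$
Each coordinate is the terminal value of a martingale with jumps bounded by 1. On the event above, its predictable variation is $O(\ell/b)\,O(b)\,\Lambda(\tau)=O(\ell)$. Any martingale $M$ with such jumps satisfies
$$
\mathrm{pr}(|M_\tau|\ge x,\ \langle M\rangle_\tau\le y)\le2\exp[-x^2/\{2(x+y)\}]
$$
(van de Geer, 1995). Take $x$ to be a large multiple of $\ell$. ∎

### D. Proofs of Theorem 2 and Proposition 1

The batch sizes satisfy
$$
b_j\ge b_0,\qquad b_j\le2b_{j-1}\ \ (j\ge2),\qquad b_j\le N_j/2\le N_{j+1}\ \ (j<J),\qquad b_J<2b_0 .
$$
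For $2\le j<J$, either $m_{j+1}=2m_j$ or $N_{j+1}\le2N_j/3$. Hence $J=O(\ell)$.

The $n+1$ variables $\tilde Z_\nu$ of Appendix A are standard normal. With probability $1-O(n^{-3})$, therefore, all of them are at most $3\ell^{1/2}$ in absolute value, and the bounds of Lemma 2 hold for every batch and for the whole sample. We work on this event.

Let $U_j$ and $\Psi_j$ refer to batch $j$. Let $Z^{(j)}$ be the value of the recursion after it has passed through batches $J,\dots,j$, so that $Z=Z^{(1)}$.

Consider $2\le j<J$, and put $\delta_j=(\ell/b_j)^{1/2}\le\ell^{-1/2}$. By Lemma 2, both $\hat I_j$ and $\Omega_j/b_j$ equal $I\{1+O(\delta_j)\}$. Throughout the batch, then, $r_k\ge IN_j/3\ge I\ell^2/3$. The lower limit in (2) is inactive and Lemma 1 applies at every step. Summing its errors gives
$$
(\hat I_jN_j)^{1/2}Z^{(j)}=(\hat I_jN_j-\Omega_j)^{1/2}Z^{(j+1)}+U_j+O(\ell\,\Omega_j/N_j),
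$$
where the last term is $O(\ell)$. Multiplying by $w_j=(I/\hat I_j)^{1/2}=1+O(\delta_j)$, we obtain
$$
(IN_j)^{1/2}Z^{(j)}=(IN_j-w_j^2\Omega_j)^{1/2}Z^{(j+1)}+w_jU_j+O(\ell).\tag{4}
$$
Now $w_j^2\Omega_j=Ib_j+O\{(b_j\ell)^{1/2}\}$ and $b_j\le N_{j+1}$, so
$$
(IN_j-w_j^2\Omega_j)^{1/2}=(IN_{j+1})^{1/2}+O(\ell^{1/2}).
$$
Also $(w_j-1)U_j=O\{\delta_j(b_j\ell)^{1/2}\}=O(\ell)$ and $U_j-\Psi_j=O(\ell)$. Since $|Z^{(j+1)}|\le3\ell^{1/2}$,
$$
(IN_j)^{1/2}Z^{(j)}=(IN_{j+1})^{1/2}Z^{(j+1)}+\Psi_j+O(\ell).\tag{5}
$$

In the first batch $r_k\ge n/8$, so (4) holds with $w_1=(4I)^{1/2}$. Here $w_1^2\Omega_1-Ib_1=O(\ell^2)$, and both $U_1$ and $\Psi_1$ are $O(\ell^{3/2})$. Thus (5) holds for $j=1$ with error $O(\ell^{3/2})$. In the last batch, both $(IN_J)^{1/2}Z^{(J)}$ and $\Psi_J$ are $O(\ell^{3/2})$. Summing over the batches yields
$$
(nI)^{1/2}Z=\sum_{i=1}^n\psi_i+O(\ell^2).
$$
Lemma 2 with $b=n$ shows that the ordinary log-rank statistic is $G_n+O(n^{-1/2}\ell)$. This proves Theorem 2.

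For Proposition 1, observe that $Z$ is increasing in $\zeta$. Outside the event $\zeta<\Phi^{-1}(1/n)$, which has probability $1/n$, we have $Z^-\le Z$. Validity follows from Theorem 1.

If $|Z^--G_n|$ exceeds the bound in Theorem 2, then so does $|Z-G_n|$ for all $\zeta$ on one side of $\Phi^{-1}(1/n)$. Each side has probability at least $1/n$, and $\zeta$ is independent of the data. The first event therefore has probability at most $n\cdot An^{-3}$. ∎

### E. Proofs of Theorem 3 and Corollary 1

Expectations are under $P$ unless marked otherwise. Let $L_n$ be the likelihood ratio of $P_\theta$ to $P$ for $n$ subjects. For any test $\varphi$ and any $c>0$,
$$
\alpha c+E(L_n-c)_+-E_\theta\varphi=E\{|L_n-c|\,|1(L_n>c)-\varphi|\}+c(\alpha-E\varphi).\tag{6}
$$
In particular $\mathcal E_n(\theta)\le\alpha c+E(L_n-c)_+$, with equality at the Neyman–Pearson critical value.

The log likelihood ratio for subject $i$ is
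$$
\theta\Delta_i\{V_i-e(\tilde T_i)\}-\int Y_i[\exp\{\theta(V_i-e)\}-1]\,d\Lambda=\theta\psi_i-\tfrac12\theta^2Q_i+O(\theta^3),\tag{7}
$$
where $Q_i=\int Y_i(V_i-e)^2d\Lambda$ lies in $[0,K]$ and has mean $I$. Let $\mu=\theta(nI)^{1/2}$ and $c=\exp(\mu z_\alpha-\mu^2/2)$, both of which are bounded. By Hoeffding's inequality for $\sum_iQ_i$ and Theorem 2, there is an event $B$ of probability $1-O(n^{-3})$ on which
$$
\log(L_n/c)=\mu(Z-z_\alpha+\rho),\qquad|\rho|\le\epsilon=O(n^{-1/2}\ell^2).\tag{8}
$$

Apply (6) with $\varphi=1(Z>z_\alpha)$. Its last term vanishes by Theorem 1. On $B$, the indicators $1(L_n>c)$ and $\varphi$ can differ only if $|Z-z_\alpha|\le\epsilon$ and $|\log(L_n/c)|\le\mu\epsilon$. Because $Z$ is exactly normal, $B$ contributes at most
$$
c(e^{\mu\epsilon}-1)\,\mathrm{pr}(|Z-z_\alpha|\le\epsilon)=O(\epsilon^2).
$$
The likelihood ratio for one subject has mean one and equals $1+O(\theta)$, so $EL_n^2=\{1+O(\theta^2)\}^n=O(1)$. By the Cauchy–Schwarz inequality, the complement of $B$ contributes $O(n^{-3/2})$. Therefore
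$$
\alpha c+E(L_n-c)_+-\mathrm{pr}_\theta(Z>z_\alpha)=O(n^{-1}\ell^4),\tag{9}
$$
which proves the upper bound in Theorem 3. The lower bound follows from Theorem 1.

For Corollary 1, let $n_1=\lceil A\ell^4\rceil$. Write $L_{n+n_1}=L_nR$, where $R$ has mean one and is independent of $L_n$. Let $c_*$ be the Neyman–Pearson critical value for $n+n_1$ subjects. By (7) and the central limit theorem, it converges to a positive constant. Put $\epsilon_1=\theta(n_1I)^{1/2}$. By (6), and by Jensen's inequality applied conditionally on $L_n$,
$$
\begin{aligned}
\mathcal E_{n+n_1}(\theta)-\mathcal E_n(\theta)&\ge E(L_nR-c_*)_+-E(L_n-c_*)_+\\
&\ge c_*(e^{\epsilon_1}-1)\,\mathrm{pr}(R\ge e^{2\epsilon_1})\,\mathrm{pr}(c_*e^{-\epsilon_1}\le L_n\le c_*).
\end{aligned}
$$
By (7), $\epsilon_1^{-1}\log R$ is asymptotically standard normal, so the first probability tends to $1-\Phi(2)$. The Berry–Esseen theorem approximates the law of $\log L_n$ by a nondegenerate normal law with error $O(n^{-1/2})=o(\epsilon_1)$. The second probability is therefore at least a constant multiple of $\epsilon_1$.

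For large $n$ the envelope thus increases by at least $\kappa_1n_1/n$, where $\kappa_1>0$ does not depend on $A$. For large enough $A$, this exceeds the loss in Theorem 3 at sample size $n+n_1$. ∎

### F. Proof of Theorem 4

Let $\beta_0=(\theta_0,\gamma_0^T)^T$ be the true parameter.

*(a)* Treat the first $\lceil n^{1/2}\rceil$ subjects as a batch with zero scores, for which (1) does nothing. By Theorem 1, $Z(\gamma_0)$ is standard normal. By Appendix A, each coordinate of $U_W(\beta_0)$ is a sum of $N$ martingale differences, each confined to a predictable interval of length 1. The Azuma–Hoeffding inequality gives $\mathrm{pr}(\gamma_0\notin\Gamma\mid\mathcal C)\le1/N$. If $\gamma_0\in\Gamma$ and $p\le\alpha$, then $1-\Phi\{Z(\gamma_0)\}\le\alpha-1/N$. Adding the two probabilities proves (a) for $\alpha\ge1/N$. For smaller $\alpha$ the test never rejects.

*(b)* The covariates are bounded, so the contribution of each failure to $U(\beta)$ or $\Omega(\beta)$ is Lipschitz in $\beta$, with a constant depending only on $q$. The maximum partial likelihood estimator from $m$ subjects has error $O_P(m^{-1/2})$ (Andersen and Gill, 1982). Together with Lemma 2, this gives
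$$
\|\hat a-a\|+|\hat I_*-I_*|=O_P(n^{-1/5}).
$$
In the rest of the proof, $U$ and $\Omega$ refer to the batch of size $N$. Statements without $O_P$ or $o_P$ hold with probability tending to one.

By Lemma 2 and the Lipschitz property, there are $\kappa_2,t_0>0$ such that the eigenvalues of $\Omega(\beta)$ exceed $\kappa_2N$ whenever $\|\beta-\beta_0\|\le t_0$. Elsewhere $\Omega(\beta)$ is positive semidefinite. Integrating along the segment from $\gamma_0$ to $\gamma$ gives
$$
\|U_W(\theta_0,\gamma)-U_W(\beta_0)\|\ge\kappa_2N\min(\|\gamma-\gamma_0\|,t_0).
$$
Since $\gamma_0\in\Gamma$, every $\gamma\in\Gamma$ satisfies $\|\gamma-\gamma_0\|=O\{(\ell/N)^{1/2}\}$. On a ball of that radius, $\Omega/N=\Sigma+O\{(\ell/N)^{1/2}\}$. The last $d$ coordinates of $\Sigma a$ vanish, so uniformly over $\Gamma$,
$$
\sum_k\xi_k=\hat a^TU(\theta_0,\gamma)=a^TU(\beta_0)+o_P(N^{1/2}),\qquad\sum_k\sigma_k^2=\hat I_*N+O_P(N^{4/5}).\tag{10}
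$$
Hence all $r_k\ge N^{9/10}/2$ and $r_D\le2N^{9/10}$. Moreover $r_{k-1}=r_k+\sigma_k^2$, where $r_0=\hat I_*N+N^{9/10}$.

Put $y_k=r_k^{1/2}Z_k$. Doob's inequality at $\beta_0$ and the Lipschitz property give a constant $A_2$ such that, uniformly over $\Gamma$,
$$
|y_D|+\max_k\Big|\sum_{k'>k}\xi_{k'}\Big|\le H=A_2(N\ell)^{1/2}.
$$
Suppose that $|y_{k'}|\le2H$ for all $k'>k$. Then $Z_{k'}^2=O(N^{1/10}\ell)$ for these indices, so Lemma 1 applies at each of them with $M=\|a\|_1+1$. Summing the errors,
$$
y_k=y_D+\sum_{k'>k}\xi_{k'}+O(N^{1/5}\ell).\tag{11}
$$
In particular $|y_k|\le2H$, so (11) holds for every $k$ by backward induction.

Take $k=0$ in (11), and use (10) with $y_D=O_P(N^{9/20})$. This gives $Z(\gamma)=(NI_*)^{-1/2}a^TU(\beta_0)+o_P(1)$, uniformly over $\Gamma$. Lemma 2 replaces $U(\beta_0)$ by the sum of the $\psi_i$ over the batch. The omitted subjects contribute $O_P(n^{1/4})$ to $\sum_i\psi_i$, and (b) follows. ∎

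### G. Proof of Proposition 2

Construct both experiments from the same covariates and survival times, and let $G_n^{(u)}$ be the statistic $G_n$ under $P^{(u)}$. Here $e(t)=1/2$ and $\psi_i^{(u)}=(V_i-1/2)M_i(t_u)$. The pair $(G_n^{(1)},G_n^{(2)})$ therefore converges to a pair $(G^{(1)},G^{(2)})$ of jointly normal variables with unit variances and correlation
$$
\{(1-e^{-t_1})/(1-e^{-t_2})\}^{1/2}<1 .
$$

In either experiment, (9) gives $\alpha c+E(L_n-c)_+=\mathcal E_n(\theta)+o(1)$. The assumptions on $\varphi_n$ and identity (6) then imply that $E\{|L_n-c|\,|1(L_n>c)-\varphi_n|\}\to0$. By (7), $\log(L_n/c)=\mu(G_n^{(u)}-z_\alpha)+o_P(1)$ with $\mu>0$ fixed. Hence $\varphi_n-1(G_n^{(u)}>z_\alpha)\to0$ in probability in experiment $u$.

End the study at $t_1$ if $G_n^{(1)}>z_\alpha$, and at $t_2$ otherwise. The observed data are those of the first experiment on this event, and those of the second on its complement. The rejection probability converges to $\mathrm{pr}\{\max(G^{(1)},G^{(2)})>z_\alpha\}$, which exceeds $\alpha$. ∎

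## References

Andersen, P. K. and Gill, R. D. (1982). Cox's regression model for counting processes: a large sample study. *Ann. Statist.* 10, 1100–1120.

Beran, R. (1987). Prepivoting to reduce level error of confidence sets. *Biometrika* 74, 457–468.

Beran, R. (1988). Prepivoting test statistics: a bootstrap view of asymptotic refinements. *J. Amer. Statist. Assoc.* 83, 687–697.

Berger, R. L. and Boos, D. D. (1994). P values maximized over a confidence set for the nuisance parameter. *J. Amer. Statist. Assoc.* 89, 1012–1016.

Bickel, P. J., Chibisov, D. M. and van Zwet, W. R. (1981). On efficiency of first and second order. *Int. Statist. Rev.* 49, 169–175.

Brannath, W., Posch, M. and Bauer, P. (2002). Recursive combination tests. *J. Amer. Statist. Assoc.* 97, 236–244.

Cox, D. R. (1972). Regression models and life-tables. *J. R. Statist. Soc. B* 34, 187–220.

Fisher, L. D. (1998). Self-designing clinical trials. *Statist. Med.* 17, 1551–1562.

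Fogarty, C. B. (2021). Prepivoted permutation tests. arXiv preprint.

Heinze, G., Gnant, M. and Schemper, M. (2003). Exact log-rank tests for unequal follow-up. *Biometrics* 59, 1151–1157.

Hodges, J. L. and Lehmann, E. L. (1970). Deficiency. *Ann. Math. Statist.* 41, 783–801.

Janssen, A. and Mayer, C.-D. (2001). Conditional studentized survival tests for randomly censored models. *Scand. J. Statist.* 28, 283–293.

Jennrich, R. I. (1984). Some exact tests for comparing survival curves in the presence of unequal right censoring. *Biometrika* 71, 57–64.

Kellerer, A. M. and Chmelevsky, D. (1983). Small-sample properties of censored-data rank tests. *Biometrics* 39, 675–682.

Koning, N. W. and van Meer, S. (2025). Anytime validity is free: inducing sequential tests. arXiv preprint.

Lei, L. and Bickel, P. J. (2021). An assumption-free exact test for fixed-design linear models with exchangeable errors. *Biometrika* 108, 397–412.

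Mantel, N. (1966). Evaluation of survival data and two new rank order statistics arising in its consideration. *Cancer Chemother. Rep.* 50, 163–170.

Neuhaus, G. (1993). Conditional rank tests for the two-sample problem under random censorship. *Ann. Statist.* 21, 1760–1779.

Peto, R. and Peto, J. (1972). Asymptotically efficient rank invariant test procedures. *J. R. Statist. Soc. A* 135, 185–207.

Romano, J. P. and Wolf, M. (2000). Finite sample nonparametric inference and large sample efficiency. *Ann. Statist.* 28, 756–778.

Samuelsen, S. O. (2003). Exact inference in the proportional hazard model: possibilities and limitations. *Lifetime Data Anal.* 9, 239–260.

ter Schure, J., Pérez-Ortiz, M. F., Ly, A. and Grünwald, P. (2024). The anytime-valid logrank test: error control under continuous monitoring with unlimited horizon. *N. Engl. J. Statist. Data Sci.* 2, 190–214.

van de Geer, S. (1995). Exponential inequalities for martingales, with application to maximum likelihood estimation for counting processes. *Ann. Statist.* 23, 1779–1801.

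Voráček, V. and Orabona, F. (2025). STaR-Bets: sequential target-recalculating bets for tighter confidence intervals. arXiv preprint.

Wang, R., Lagakos, S. W. and Gray, R. J. (2010). Testing and interval estimation for two-sample survival comparisons with small sample sizes and unequal censoring. *Biostatistics* 11, 676–692.

Wen, K., Wang, T. and Wang, Y. (2025). Residual permutation test for regression coefficient testing. *Ann. Statist.* 53, 724–748.
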